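\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
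\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Superrigidity of lattice actions on injective metric spaces\\ of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We describe the orbits of an arbitrary isometric action of a higher rank lattice on an injective metric space of finite asymptotic rank. The space may be non-proper and infinite-dimensional, the lattice may be non-uniform, and the local fields may have any characteristic.

The orbits are governed by a Weyl-invariant polyhedral seminorm. It gives the translation lengths exactly and bounds the displacement from below up to an additive constant. For uniform lattices, it also bounds the displacement from above up to a logarithm.

For lattices in almost simple groups, we deduce that a cobounded action on an unbounded space of this kind is automatically proper, and exists only if the lattice is uniform and the Weyl group has type $B$ or $D$. In particular, if $m=3$ or $m\geq 5$, no lattice in $\SL(m,\K)$ has such an action. Haettel had obtained this obstruction for proper actions of $\SL(m,\K)$ itself.
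\end{minipage}
\end{center}

\section*{Introduction}

This article studies how a lattice in a semisimple group of higher rank can act on an injective metric space, that is, on a geodesic space in which pairwise intersecting closed balls always have a common point.

\medskip

The basic examples are due to Haettel~\cite{haettel}. For a local field $\K$, he showed that $\GL(m,\K)$ acts properly and cocompactly on an injective space of norms on $\K^m$, and he deduced similar actions for most classical groups (see also~\cite{haettel_lattices}). He also found an obstruction. If $m=3$ or $m\geq 5$, and $\K$ has characteristic different from $2$, then $\SL(m,\K)$ has no proper cobounded action on an injective space. His argument relies on torsion in the diagonal subgroup, and he asked what happens for uniform lattices. We will show that the obstruction comes from a superrigidity theorem, which holds for all lattices and requires neither properness nor coboundedness.

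\medskip

Some assumption on the space is needed, since every isometric action extends to the injective hull. We say that an injective space has \emph{rank at most $n$} if, for some $\delta>0$, it contains no isometric copy of the cube $[0,\delta]^{n+1}$ with the $\ell^\infty$ metric. J\o rgensen and Lang proved that this is equivalent to having asymptotic rank at most $n$, and also to their $(n,\ast)$-hyperbolicity condition (see~\cite[Theorem~1.2]{jorgensen_lang}). The following injective spaces have finite rank:
\begin{itemize}
\item those of finite dimension;
\item proper spaces with a cocompact isometry group (\cite[Theorem~1.4]{jorgensen_lang}), such as the infinite-dimensional space of all norms on $\R^m$;
\item spaces with a proper cobounded action of a discrete group, and injective hulls of Helly graphs of bounded valence (count the vertices of a large cube);
\item injective hulls of Gromov-hyperbolic spaces, and more generally of $(n,\ast)$-hyperbolic spaces.
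\end{itemize}

\subsection*{Superrigidity}

Throughout the article, $G=\prod_i \mathbf{G}_i(\K_i)$ is a finite product, where $\K_i$ is a local field and $\mathbf{G}_i$ is a connected, simply connected, almost simple, isotropic group over $\K_i$. We assume that the total rank $r$ is at least $2$, and $\Gamma$ denotes an irreducible lattice in $G$. Let $W$ be the Weyl group, acting on $\fa\simeq\R^r$. Let $\kappa,\ell:G\to\fa^+$ be the Cartan and Jordan projections. For a $W$-invariant seminorm $N$ on $\fa$ we write $N(g)=N(\kappa(g))$. We write $|g|$ for the Euclidean norm of $\kappa(g)$.

\begin{mthm}[Section~\ref{sec:superrigid}]\label{thm:A}
Let $\Gamma$ act by isometries on an injective metric space $E$ of rank at most $n$, and let $o\in E$. There is a unique $W$-invariant seminorm $N$ on $\fa$ such that
$$\forall\gamma\in\Gamma,\quad \lim_{k\to\infty}\frac{d(o,\gamma^k o)}{k}=N(\ell(\gamma)).$$
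Moreover, the following hold for some constant $C$.
\begin{enumerate}
\item We have $N=\max(|\lambda_1|,\dots,|\lambda_n|)$ for some linear forms $\lambda_i$ on $\fa$.
\item For every $\gamma\in\Gamma$, we have $d(o,\gamma o)\geq N(\gamma)-C$.
\item If $\Gamma$ is uniform, we have $d(o,\gamma o)\leq N(\gamma)+C\log(2+|\gamma|)$ for every $\gamma\in\Gamma$.
\end{enumerate}
\end{mthm}

The logarithm cannot be removed. Indeed, the combinatorial horoball over a Cayley graph of $\Gamma$ is hyperbolic (see~\cite{groves_manning}), and the action on its injective hull has $N=0$ and logarithmic growth.

\medskip

The closest earlier results concern hyperbolic spaces, which correspond to $n=1$. Haettel proved that actions on them are elementary when all factors of $G$ have higher rank (see~\cite{haettel_hyperbolic}). Bader, Caprace, Furman and Sisto showed that, in general, the non-degenerate actions come from rank one factors (see~\cite{bcfs}). Fioravanti proved superrigidity for median spaces of finite rank (see~\cite{fioravanti}). In these settings a simple factor of higher rank never contributes, whereas it does act on Haettel's spaces of norms. Applied to those spaces, Theorem~\ref{thm:A} describes the growth of the linear representations of $\Gamma$ over local fields. It is thus a metric counterpart of Margulis's superrigidity theorem (see~\cite{margulis}).

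\subsection*{Almost simple groups}

If $G$ is almost simple, let $n(W)$ denote the least number of pairs $\pm\lambda$ in a non-empty set of non-zero linear forms on $\fa$ which is invariant under $W$ and $-1$. The sizes of the orbits of the fundamental weights give the following values, where $A_3$ is regarded as $D_3$.
$$\begin{array}{c|cccccccc}
W & A_r\ (r\neq 3) & B_r & D_r & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
n(W) & r+1 & r & r & 3 & 12 & 27 & 28 & 120
\end{array}$$

\begin{mcor}[Corollary~\ref{cor:dichotomy}]\label{cor:B}
Assume that $G$ is almost simple, and let $\Gamma$ act on an injective space of rank at most $n$. Either $d(o,\gamma o)$ grows at most logarithmically in the word length of $\gamma$, or the action is proper and $n\geq n(W)$. The bound $n(W)$ is attained for all split real groups, and for $\SL(m,\K)$ with $m\neq 4$.
\end{mcor}

\subsection*{Cobounded actions}

For cobounded actions, the logarithmic alternative disappears.

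\begin{mthm}[Theorem~\ref{thm:cobounded}]\label{thm:C}
Assume that $G$ is almost simple, and that $\Gamma$ acts coboundedly on an unbounded injective space of finite rank. Then the action is proper, $\Gamma$ is uniform, $W$ has type $B_r$ or $D_r$ (including $A_3$), and $(\fa,N)$ is isometric to $\ell^\infty_r$.
\end{mthm}

So if $\Gamma$ is $\SL(m,\Z)$ with $m\geq3$, or any lattice in $\SL(m,\K)$ with $m=3$ or $m\geq5$, then every proper injective space on which $\Gamma$ acts cocompactly is compact. A proper cobounded action of $\Gamma$ forces finite rank, so Haettel's obstruction and a negative answer to his question are special cases, in every characteristic. Weyl groups were first used to obstruct injectivity by Hoda~\cite{hoda} and Haettel~\cite{haettel}.

\medskip

We have not been able to settle the following two points.

\begin{question}
Does Theorem~\ref{thm:C} hold without the finite rank assumption? Does the upper bound in Theorem~\ref{thm:A} hold for non-uniform lattices?
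\end{question}

\subsection*{Structure of the article}

Sections~\ref{sec:rank} and~\ref{sec:lattices} collect what we need about injective spaces and about lattices. Section~\ref{sec:cocycles} contains a rigidity result for real cocycles over extensions of the Furstenberg boundary. As in the work of Margulis~\cite{margulis} and of Bader and Furman~\cite{bader_furman}, it rests on amenability and on the ergodicity of singular tori. In Section~\ref{sec:horofunctions}, finite rank is used as a substitute for linear algebra, in order to apply this result to horofunctions. We prove Theorem~\ref{thm:A} in Section~\ref{sec:superrigid}, and its consequences in Section~\ref{sec:simple}.

\section{Injective metric spaces of finite rank}\label{sec:rank}

For a metric space $Y$, let $\Delta(Y)$ be the set of functions $f:Y\to\R$ such that $f(x)+f(y)\geq d(x,y)$ for all $x,y$. Its minimal elements, with the supremum metric, form the injective hull of $Y$. There is a retraction of $\Delta(Y)$ onto the hull which is $1$-Lipschitz and commutes with isometries (see~\cite{dress} and~\cite[Section~3]{lang}). We will use the rank assumption through the following configurations, which are a weighted form of those in~\cite{dress,jorgensen_lang}.

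\begin{defi}
Let $Q:I\times J\to[-\infty,\infty)$ be a kernel, and let $\delta>0$.
\begin{itemize}
\item A \emph{directed $m$-frame of gap $\delta$} consists of $x_i\in I$, $y_i\in J$ and weights $p_i,q_i\in\R$, for $1\leq i\leq m$, such that
$$Q(x_i,y_i)>p_i+q_i+\delta,\qquad Q(x_i,y_j)<p_i+q_j\ \text{ for } j\neq i.$$
\item If $I=J$ and $Q$ is symmetric, an \emph{$m$-frame of gap $\delta$} consists of $z_i\in I$ and weights $p_i\in\R$, for $i=\pm1,\dots,\pm m$, such that
$$Q(z_i,z_{-i})>p_i+p_{-i}+\delta,\qquad Q(z_i,z_j)<p_i+p_j\ \text{ for } j\neq\pm i.$$
We call $z_i$ and $z_{-i}$ \emph{partners}.
\end{itemize}
\end{defi}

The inequalities are strict, so frames persist under small perturbations of the kernel. Their existence is not affected by adding to the kernel a function of one variable (the same function of each variable, in the symmetric case).

\begin{lem}\label{lem:cube}
If the metric of an injective space $E$ has an $m$-frame of gap $\delta$ with $m\geq2$, then $E$ contains an isometric copy of $[0,\delta]^m$.
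\end{lem}

\begin{proof}
For $j\neq\pm i$, the triangle inequality gives $d(z_j,z_{-j})<p_j+p_{-j}+2p_i$, so $p_i>0$. For $t\in[0,\delta]^m$ and $i>0$, let $f_t(z_i)=p_i+t_i$ and $f_t(z_{-i})=d(z_i,z_{-i})-f_t(z_i)>p_{-i}$. Then $f_t(z_i)+f_t(z_j)\geq d(z_i,z_j)$, with equality for partners. So $t\mapsto f_t$ embeds the cube isometrically in the injective hull of $\{z_i\}$, which embeds isometrically in $E$.
\end{proof}

A maximal directed frame plays the role of a basis.

\begin{lem}\label{lem:basis}
Let $Q:I\times J\to\R$ be such that $s(y)=\sup_xQ(x,y)$ is finite for every $y$. Assume that $(x_i,y_i,p_i,q_i)$ is a directed $m$-frame of gap $\delta$, and that there is no directed $(m+1)$-frame of gap $\delta$. Then
$$\forall y\in J,\quad s(y)\leq\max_iQ(x_i,y)+C,$$
where $C$ depends only on $\delta$ and on the numbers $p_i,q_i,s(y_i)$.
\end{lem}

\begin{proof}
Fix $p>\max_i(s(y_i)-q_i)$. Given $y$, choose $x$ with $Q(x,y)>s(y)-1$, and let $q=s(y)-1-p-\delta$. Adding $(x,y,p,q)$ does not produce a frame. The only possible reason is that $Q(x_i,y)\geq p_i+q$ for some $i$.
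\end{proof}

\begin{lem}\label{lem:lipschitz}
Let a group act by isometries on an injective space $E$, and on a set $V$ with a pseudometric $\rho$, possibly taking infinite values. Assume that some equivariant map $\pi:V\to E$ satisfies $d(\pi v,\pi v')\leq\rho(v,v')+C$. Then there is an equivariant $1$-Lipschitz map $V\to E$.
\end{lem}

\begin{proof}
The function $f_v(z)=C/2+\inf_{v'}\big(\rho(v,v')+d(\pi v',z)\big)$ belongs to $\Delta(E)$, and $v\mapsto f_v$ is equivariant and $1$-Lipschitz. Compose this map with the retraction $\Delta(E)\to E$.
\end{proof}

\section{Lattices in semisimple groups}\label{sec:lattices}

We refer to~\cite{margulis} and~\cite[Chapters~6 and~8]{benoist_quint} for the structure of $G$. Let $A$ be a maximal split torus, let $Z$ be its centralizer, and let $P=ZU$ and $P^-=ZU^-$ be opposite minimal parabolic subgroups. The quotient $Z/A$ is compact. There is a homomorphism $\nu:Z\to\fa$ with compact kernel and cocompact image, and every continuous homomorphism $P\to\R$ is induced by $\lambda\circ\nu$ for some $\lambda\in\fa^*$. For a simple root $\alpha$, we denote by $U_{\pm\alpha}$ the root groups (including the multiples of $\pm\alpha$), and by $A_\alpha$ the kernel of $\alpha$ in $A$. Since $r\geq2$, the group $A_\alpha$ is not compact.

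\medskip

Let $X$ be the product of the symmetric spaces and Bruhat--Tits buildings of the factors. Let $x_0$ be a special point of the standard flat and let $K$ be its stabilizer. A $W$-invariant seminorm $N$ defines a $G$-invariant pseudometric $N(\cdot,\cdot)$ on $X$. It is given by $N$ on each flat, and $N(x_0,gx_0)=N(g)$ (see~\cite{klm}).

\medskip

We endow $G/P$ with its $K$-invariant probability measure, and we denote by $\xi_0,\eta_0\in G/P$ the points fixed by $P$ and $P^-$. The map $g\mapsto(g\xi_0,g\eta_0)$ identifies $G/Z$ with the conull set of opposite pairs. The Iwasawa cocycle $\sigma:G\times G/P\to\fa$ is defined by $\sigma(g,k\xi_0)=\nu(z)$ if $k\in K$, $z\in Z$ and $gk\in KzU$. It is continuous. The set $\sigma(g,G/P)$ contains $W\kappa(g)$ and lies in its convex hull. Hence, if we let $N_\lambda(v)=\max_{w\in W}|\lambda(wv)|$ for $\lambda\in\fa^*$, we have
\begin{equation}\label{eq:kostant}
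N_\lambda(g)=\max_{\xi\in G/P}|\lambda\sigma(g,\xi)|.
\end{equation}
The Jordan projection is $\ell(g)=\lim\kappa(g^k)/k$.

\medskip

We use three facts, which also apply to the finite index subgroups of $\Gamma$.
\begin{enumerate}
\item[(L1)] Every closed non-compact subgroup of $G$ acts ergodically on $\Gamma\bs G$ (\cite{howe_moore}).
\item[(L2)] Every homomorphism $\Gamma\to\R$ is trivial (\cite{margulis}).
\item[(L3)] A Borel $2$-cocycle $G\times G\to\R$ whose restriction to $\Gamma$ is a coboundary is itself a Borel coboundary.
\end{enumerate}
Let us recall how (L3) follows from the literature. Borel and continuous cohomology with real coefficients agree (\cite{austin_moore}). The space $H^2_c(G,\R)$ is spanned by the K\"ahler classes of the Hermitian factors, which are bounded (\cite{borel_wallach,guichardet_wigner,dupont}). So we may assume that the cocycle is bounded and continuous. A primitive on $\Gamma$ is then a quasimorphism, and it is bounded by (L2) and the theorem of Burger and Monod~\cite{burger_monod}. Finally, restriction to a lattice is injective in bounded cohomology (\cite[Section~8.6]{monod}).

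\medskip

The following closing lemma is classical (compare~\cite{benoist}).

\begin{lem}\label{lem:closing}
Let $g\in G$, let $a\in A$ with $\nu(a)$ in the open Weyl chamber, and let $\eps>0$. There are arbitrarily large $k$, and $g_1,g_2$ arbitrarily close to $1$, such that $\gamma=gg_1a^kg_2g^{-1}$ belongs to $\Gamma$ and $|\ell(\gamma)-k\nu(a)|\leq\eps$. In particular, the directions of the vectors $\ell(\gamma)$, for $\gamma\in\Gamma$, are dense in $\fa^+$.
\end{lem}

\begin{proof}
Poincar\'e recurrence for $a$ on $\Gamma\bs G$ provides elements $\gamma\in\Gamma$ of this form. Such an element is conjugate to $g'=g_2g_1a^k$. For $v\in U^-$ we have
$$\sigma(a^k,v\xi_0)=k\nu(a)+\sigma(a^kva^{-k},\xi_0)-\sigma(v,\xi_0).$$
So, given $\eps'>0$, there is a neighbourhood $O$ of $\xi_0$ such that $g'O\subset O$ and $|\sigma(g',\cdot)-k\nu(a)|\leq\eps'$ on $O$, provided that $k$ is large and $g_1,g_2$ are close to $1$. Let $\lambda$ be a dominant unit form, so that $\lambda\kappa=\max_\xi\lambda\sigma(\cdot,\xi)$ is subadditive. Iterating $g'$ on $O$ gives $\lambda\ell(g')\geq k\lambda\nu(a)-\eps'$. We also have $\lambda\ell(g')\leq\lambda\kappa(g')\leq k\lambda\nu(a)+\eps'$ if $g_2g_1$ is close enough to $1$. The dominant forms span $\fa^*$, so the result follows.
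\end{proof}

\section{Cocycles with a pairing are standard}\label{sec:cocycles}

This section does not involve the space $E$. All maps are measurable, and all identities hold almost everywhere. By the \emph{median} of a real random variable we mean its least median.

\medskip

An \emph{extension} is a standard Borel $\Gamma$-space $B$ with an equivariant map $b\mapsto\xi(b)$ to $G/P$ and an equivariant family of probability measures on the fibres. This makes $B$ a probability space with a quasi-invariant measure. A \emph{section} of a cocycle $c:\Gamma\times B\to\R$ is a function $u$ such that $u(\gamma b)=u(b)+c(\gamma,b)$. Two cocycles are cohomologous if their difference has a section. The \emph{difference cocycle} of $c$ is $c(\gamma,b)-c(\gamma,b_1)$, defined on pairs $(b,b_1)$ in the same fibre.

\begin{pro}\label{pro:cocycle}
Let $c,c'$ be cocycles on ergodic extensions $B,B'$. Let $\Pi:B\times B'\to[-\infty,0]$ be finite on a set of positive measure, and assume that
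\begin{equation}\label{eq:pairing}
\Pi(\gamma b,\gamma b')=\Pi(b,b')-c(\gamma,b)-c'(\gamma,b').
\end{equation}
Then there are $\lambda\in\fa^*$, a function $u:B\to\R$ and a constant $C$ such that
$$c(\gamma,b)=\lambda\sigma(\gamma,\xi(b))+u(\gamma b)-u(b),\qquad u\geq-C,\qquad \Pi(b,b')+u(b)\leq C.$$
\end{pro}

The inequality $\Pi\leq0$ will only be used for the two bounds, in Section~\ref{subsec:bounds}.

\subsection{Two lemmas on sections}

For an extension $B$, let $\widetilde B=\{(g,b)\mid\xi(b)=g\xi_0\}$ and $\Omega_B=\Gamma\bs\widetilde B$. The group $P$ acts on the right on the first coordinate, and it preserves a natural probability measure on $\Omega_B$. The $Z$-invariant functions on $\widetilde B$ are the functions of $(b,g\eta_0)\in B\times G/P$. The first lemma is the Mautner phenomenon, in the form of relative metric ergodicity (see~\cite{bader_furman}).

\begin{lem}\label{lem:mautner}
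Let $c$ be a cocycle on an extension $B$, and let $\Theta:B\times G/P\to\R\cup\{\ast\}$ satisfy $\Theta(\gamma b,\gamma\eta)=\Theta(b,\eta)+c(\gamma,b)$, with the convention $\ast+t=\ast$. Then $\Theta$ does not depend on $\eta$. In particular, if $B$ is ergodic, then $\Gamma$ is ergodic on $B\times G/P$ and $Z$ is ergodic on $\Omega_B$.
\end{lem}

\begin{proof}
Truncate the distance of $\R$ at $1$, and put $\ast$ at distance $1$ from $\R$. For $v\in U$, the distance between $\Theta(b,gv\eta_0)$ and $\Theta(b,g\eta_0)$ is a function on $\Omega_B$. Its integral does not change when $v$ is conjugated by $Z$. The integral tends to $0$ as $v\to1$, since translations are continuous for local convergence in measure. Every $v$ has $Z$-conjugates tending to $1$, so the integral vanishes. This suffices, because $U\eta_0$ is conull.
\end{proof}

The second lemma is in the spirit of the work of Moore and Schmidt~\cite{moore_schmidt}.

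\begin{lem}\label{lem:descent}
Let $B\to B_1$ be a factor map of ergodic extensions, and let $c$ be a cocycle on $B$. If the difference cocycle has a section $s$ on $B\times_{B_1}B$, then $c$ is cohomologous to a cocycle coming from $B_1$.
\end{lem}

\begin{proof}
We work in the fibres of $B\to B_1$. For $b,b_1$ in a fibre, consider the random variable $D_{b,b_1}(w)=s(b,w)-s(b_1,w)$ on this fibre, and let $m(b,b_1)$ be its median. Then $m$ is a section of the difference cocycle. Say that $b_1$ is $R$-close to $b$ if $D_{b,b_1}$ lies in some interval of length $R$ with probability more than $9/10$. By ergodicity, the probability that $b_1$ is $R$-close to $b$ does not depend on $b$. Fix $R$ such that it exceeds $1/2$.

Almost any two points of a fibre are then $R$-close to a common point. So $D_{b,b_1}$ lies within $2R$ of its median with probability more than $8/10$. Since $D_{b,b_1}+D_{b_1,b_2}=D_{b,b_2}$, we deduce that $|m(b,b_1)+m(b_1,b_2)-m(b,b_2)|\leq6R$. Hence
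$$m'(b,b_1)=\int\big(m(b,w)-m(b_1,w)\big)\,dw$$
is well defined. It is a section, and it is additive: $m'(b,b_1)+m'(b_1,b_2)=m'(b,b_2)$. So $m'(b,b_1)=t(b)-t(b_1)$, where $t(b)$ is the median of $m'(b,\cdot)$. The cocycle $c(\gamma,b)-t(\gamma b)+t(b)$ is therefore constant on fibres.
\end{proof}

\subsection{Reduction to finite fibres}

We begin the proof of Proposition~\ref{pro:cocycle}. For $\xi,\eta\in G/P$, join a point $b$ over $\xi$ to a point $b'$ over $\eta$ if $\Pi(b,b')$ is finite. By Lemma~\ref{lem:mautner}, the set of neighbours of a vertex of this bipartite graph has a constant measure $\theta>0$.

Call a set of vertices closed if almost no edge joins it to its complement. A non-null closed set has measure at least $\theta$ on each side. So the closed sets have finitely many atoms, which we call components. By Fubini's theorem, for almost every $b$, the vertices joined to $b$ by a set of paths of positive measure form a closed set. This set is the component of $b$.

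Let $b,b_1$ lie over $\xi$. If they are in different components, let $\Theta(b,b_1,\eta)=\ast$. Otherwise, take the least $j\geq1$ such that the paths $b=e_0,e'_1,e_1,\dots,e'_j,e_j=b_1$ have positive measure, and let $\Theta(b,b_1,\eta)$ be the median over these paths of
$$\sum_{i=1}^j\big(\Pi(e_i,e'_i)-\Pi(e_{i-1},e'_i)\big).$$
By~\eqref{eq:pairing}, the function $\Theta$ transforms by the difference cocycle. By Lemma~\ref{lem:mautner}, it does not depend on $\eta$. So the components define a factor $B_1$ of $B$ with finite fibres, and $c$ descends to $B_1$ by Lemma~\ref{lem:descent}. The same holds for $B'$. Correct $\Pi$ by the transfer functions, and replace it on each component by the median of its finite values.

We obtain a \emph{matched system}. By this we mean cocycles $c,c'$ on ergodic extensions $B_1,B_1'$ whose fibres have $k$ points, together with a function $\Pi$ satisfying~\eqref{eq:pairing} which is finite exactly on the graph of a bijection between the fibres over $\xi$ and $\eta$, for almost all $\xi,\eta$. Among the matched systems for which $B_1$ is a factor of $B$ and $c$ is cohomologous to the original cocycle, choose one with $k$ minimal.

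\subsection{Holonomy}

Let $L_\xi$ be the product of the fibre of $B_1$ over $\xi$ with $\R$, and define $L'_\eta$ similarly. Let $\Gamma$ act by $\gamma(b,t)=(\gamma b,t+c(\gamma,b))$ and $\gamma(b',t)=(\gamma b',t-c'(\gamma,b'))$. The bijections $m_{\xi,\eta}:L_\xi\to L'_\eta$ given by $(b,t)\mapsto(b',t+\Pi(b,b'))$, for matched $b,b'$, are equivariant. After numbering the fibres, they belong to the group $\R^k\rtimes\mathfrak S_k$. Consider the holonomy
$$H(\xi,\xi_1,\eta,\eta_1)=m_{\xi,\eta_1}^{-1}\,m_{\xi_1,\eta_1}\,m_{\xi_1,\eta}^{-1}\,m_{\xi,\eta}:L_\xi\to L_\xi.$$
Let $\alpha,\beta$ be simple roots, and let $v^-\in U_{-\alpha}$ and $v\in U_\beta$ be such that $v^-\xi_0$ and $v\eta_0$ are opposite. The \emph{elementary holonomy}
$$H_{v^-,v}(g)=H(g\xi_0,gv^-\xi_0,g\eta_0,gv\eta_0)$$
is defined for almost every $g\in G$. For $z\in Z$, we have $H_{v^-,v}(gz)=H_{zv^-z^{-1},zvz^{-1}}(g)$.

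\begin{lem}\label{lem:holonomy}
If $\alpha\neq\beta$, then $H_{v^-,v}$ is trivial. If $\alpha=\beta$, it is invariant under $A_\alpha$ and its permutation part is trivial.
\end{lem}

\begin{proof}
Assume that $\alpha\neq\beta$. Then $v$ and $v^-$ commute. Writing $m(g)=m_{g\xi_0,g\eta_0}$, we get
$$H_{v^-,v}(g)=m(gv)^{-1}m(gvv^-)m(gv^-)^{-1}m(g),$$
which tends to the identity locally in measure as $v,v^-\to1$. Define the size of an element of $\R^k\rtimes\mathfrak S_k$ to be $1$ if its permutation part is non-trivial, and its norm truncated at $1$ otherwise. Size is invariant under conjugation, so the size of $H_{v^-,v}$ is a function on $\Gamma\bs G$. Its integral does not change when $(v^-,v)$ is conjugated by $A$. Some element of $A$ contracts both $v^-$ and $v$, so this integral vanishes.

\medskip

Assume that $\alpha=\beta$. The invariance holds because $A_\alpha$ centralizes $U_{\pm\alpha}$. Let $\Omega=\Omega_{B_1}$, and let $\Omega^{(2)}$ be its fibred square over $\Gamma\bs G$. By (L1), both spaces have finitely many $A_\alpha$-ergodic components. An \emph{$A_\alpha$-section} is an $A_\alpha$-invariant function of $(g,b,b_1)$ which transforms under $\Gamma$ by the difference cocycle. Let $D\subset\Omega^{(2)}$ be the union of the components over which there is an $A_\alpha$-section. The translation part of $H_{v^-,v}$ gives such a section over the graph of the permutation part. So it suffices to show that $D$ is the diagonal.

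The set $D$ is $Z$-invariant, since $Z$ centralizes $A_\alpha$. It is an equivalence relation on the fibres: transitivity follows by averaging $s(b,b_1)+s(b_1,b_2)$ over the possible points $b_1$. Averaging $s(b,w)-s(b_1,w)$ over the class of $b$ gives an additive $A_\alpha$-section over $D$. The additive $A_\alpha$-sections over $D$ form an affine space $\mathcal S$, on which $Z$ acts continuously. Its direction $V$ is the space of $A_\alpha$-invariant functions on $\Omega$ with zero sum on each class. The space $V$ is finite-dimensional, and it has no non-zero $Z$-invariant vector by Lemma~\ref{lem:mautner}.

A closed finite index subgroup $A'$ of $A$ acts trivially on $V$, hence by translations on $\mathcal S$. Since $A'$ is central in $Z$, the translation vectors are $Z$-invariant, hence zero. So the action on $\mathcal S$ factors through the compact group $Z/A'$, and it has a fixed point $s$. Extend $s$ by $\ast$ outside $D$. It is a function of $(b,b_1,\eta)$, and by Lemma~\ref{lem:mautner} it does not depend on $\eta$. Thus $D$ is an invariant equivalence relation on $B_1$, and $c$ descends to the quotient by Lemma~\ref{lem:descent}.

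If $b',b_1'$ are matched with $b,b_1$, the function $-s(b,b_1)-\Pi(b,b')+\Pi(b_1,b_1')$ transforms by the difference cocycle of $c'$. By the same two lemmas, the relation matched with $D$ does not depend on $\xi$, and $c'$ descends to the corresponding quotient of $B_1'$. Taking medians again, we get a matched system on the two quotients. By minimality of $k$, the relation $D$ is the diagonal.
\end{proof}

Fix a reduced expression of the longest element of $W$. Almost every pair $(\xi,\xi_1)$ is joined by a unique gallery $(\xi^i)$ of this type, and almost every pair $(\eta,\eta_1)$ by a unique gallery $(\eta^j)$. The galleries depend $G$-equivariantly on their endpoints. So the quadruple $(\xi^{i-1},\xi^i,\eta^{j-1},\eta^j)$ has the same measure class as $(g\xi_0,gv^-\xi_0,g\eta_0,gv\eta_0)$, where $(g,v^-,v)$ ranges over $G\times U_{-\alpha}\times U_\beta$ for suitable $\alpha,\beta$. Now $H(\xi,\xi_1,\eta,\eta_1)$ is a product of conjugates of the holonomies of these quadruples. By Lemma~\ref{lem:holonomy}, its permutation part is trivial.

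The matchings therefore identify all the fibres with one finite set $I$. That is, $B_1=B_1'=G/P\times I$, where $I$ is a transitive $\Gamma$-set, and the matching is the identity of $I$. Let $\Gamma_1$ be the stabilizer of a point of $I$. Over this point, $c$ and $c'$ are $\Gamma_1$-cocycles on $G/P$, and $\Pi$ is a finite function on $G/P\times G/P$. Its cross-ratio
$$\Pi(\xi,\eta)-\Pi(\xi_1,\eta)+\Pi(\xi_1,\eta_1)-\Pi(\xi,\eta_1)$$
is a sum of elementary ones. By Lemma~\ref{lem:holonomy} and (L1) for $\Gamma_1$, each elementary cross-ratio is independent of $g$. Hence the cross-ratio is $G$-invariant.

It follows that, for each $g\in G$, we may write
$$\Pi(\xi,\eta)-\Pi(g\xi,g\eta)=\psi(g,\xi)+\psi'(g,\eta).$$
The function $\psi(g,\cdot)$ is unique up to a constant. We normalize its median to be zero, so that it depends measurably on $g$. By uniqueness, $\psi(gg',\xi)-\psi(g,g'\xi)-\psi(g',\xi)$ does not depend on $\xi$, and it defines a Borel $2$-cocycle on $G$. For $\gamma\in\Gamma_1$, the function $\psi(\gamma,\cdot)-c(\gamma,\cdot)$ is constant, so this $2$-cocycle is a coboundary on $\Gamma_1$. By (L3), we may change $\psi$ by constants so that it becomes a $G$-cocycle. By (L2), it then agrees with $c$ on $\Gamma_1$.

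By Mackey's description of cocycles over homogeneous spaces (see~\cite[Section~4.2]{zimmer}), $\psi$ is cohomologous to $\lambda\sigma$ for some $\lambda\in\fa^*$. A $\Gamma_1$-section of $c-\lambda\sigma$ over our point of $I$ extends to a $\Gamma$-section over $B_1$. This proves the first assertion of Proposition~\ref{pro:cocycle}.

\subsection{The two bounds}\label{subsec:bounds}

We return to the original $B$, $B'$ and $\Pi$. By symmetry, we have $\lambda,u$ for $c$ and $\lambda',u'$ for $c'$. Let $\Psi(b,b')=\Pi(b,b')+u(b)+u'(b')$, and let $\overline\Psi(\xi,\eta)$ be the median of its finite values over $(\xi,\eta)$. Under $\gamma$, both functions decrease by $\lambda\sigma(\gamma,\xi)+\lambda'\sigma(\gamma,\eta)$. So $J=\Psi-\overline\Psi$ is $\Gamma$-invariant. By Lemma~\ref{lem:mautner}, the law of $J(b,\cdot)$ on the fibre over $\eta$ does not depend on $(b,\eta)$, and the same holds with the roles of $b$ and $b'$ exchanged.

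The function
$$g\mapsto\overline\Psi(g\xi_0,g\eta_0)+\lambda\sigma(g,\xi_0)+\lambda'\sigma(g,\eta_0)$$
is defined on $\Gamma\bs G$, and right translation by $z\in Z$ adds a constant to it. This constant is zero because the measure is finite and invariant. So the function is constant by (L1). In particular, $\overline\Psi$ is $K$-invariant.

Let $t<\operatorname{ess\,sup}J$ and $t'<\operatorname{ess\,sup}\overline\Psi$ be real numbers, and let $\Sigma=\{J>t,\ \overline\Psi>t'\}\subset B\times B'$. By the above, almost all slices of $\Sigma$, in either direction, have the same measure $\eps>0$. Since $\Pi\leq0$, we have $u+u'>t+t'$ on $\Sigma$.

Choose $C_1$ such that $\{u'>C_1\}$ has measure less than $\eps$. Almost every slice of $\Sigma$ meets $\{u'\leq C_1\}$, so $u\geq t+t'-C_1$. In the same way, $u'$ is bounded below.

Choose $C_2$, independent of $t,t'$, such that $\{u>C_2\}$ and $\{u'>C_2\}$ both have measure less than $1/2$. The normalized measure on $\Sigma$ projects to the given measures on $B$ and $B'$. So $u,u'\leq C_2$ on a non-null part of $\Sigma$, and $t+t'<2C_2$. Hence $\Psi\leq2C_2$, and $\Pi+u\leq2C_2-u'$ is bounded above. This concludes the proof of Proposition~\ref{pro:cocycle}. \qed

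\section{Horofunctions are controlled by linear forms}\label{sec:horofunctions}

From now on, $\Gamma$ acts on an injective space $E$ of rank at most $n$, and we may assume that $n\geq1$. We endow $\Gamma$ with the left-invariant pseudometric $d(x,y)=d(xo,yo)$. By Lemma~\ref{lem:cube}, we may fix $\delta>0$ such that $E$, and hence $(\Gamma,d)$, has no $(n+1)$-frame of gap $\delta$. In this section, $\alpha$ and $\beta$ denote elements of $\Gamma$.

A \emph{horofunction} is a pointwise limit of functions $d(\cdot,x_k)-d(1,x_k)$ on $\Gamma$, with $x_k\in\Gamma$.

\begin{pro}\label{pro:horo}
For every horofunction $h$, there are $\lambda\in\fa^*$ and a constant $C$ such that
$$\forall\gamma\in\Gamma,\qquad N_\lambda(\gamma)\leq d(1,\gamma)+C\quad\text{and}\quad -h(\gamma)\leq N_\lambda(\gamma)+C.$$
\end{pro}

\subsection{Families of Lipschitz functions}

For a function $f$ on $\Gamma$, let $\gamma f=f(\gamma^{-1}\,\cdot\,)$. Let $\cL$ be the compact metrizable space of $1$-Lipschitz functions vanishing at $1$. The group $\Gamma$ acts on $\cL$ by $\gamma\cdot f=\gamma f-c(\gamma,f)$, where $c(\gamma,f)=f(\gamma^{-1})$ is a cocycle. The pairing
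$$\pair{f}{f'}=\inf_{x\in\Gamma}\big(f(x)+f'(x)\big)$$
is upper semicontinuous. On $\cL$, it is non-positive and satisfies~\eqref{eq:pairing}.

A \emph{family} is a non-empty closed invariant subset $\cF\subset\cL$. Since $P$ is amenable, there is an ergodic $P$-invariant probability measure on $\Gamma\bs(G\times\cF)$ projecting to the Haar measure. Equivalently, $G/P\times\cF$ can be made into an ergodic extension. We call $\cF$ \emph{standard} if this can be done in such a way that $c$ is cohomologous to some $\lambda\sigma$ by a bounded function $u$. We say that $f$ \emph{controls} $h$ if $\pair{f}{\alpha h}>-\infty$ for some $\alpha\in\Gamma$.

\begin{lem}\label{lem:enough}
If the elements of some standard family all control $h$, then Proposition~\ref{pro:horo} holds for $h$.
\end{lem}

\begin{proof}
There is $C$ such that $|f(\gamma^{-1})-\lambda\sigma(\gamma,\xi)|\leq C$ for all $\gamma$ and almost all $(\xi,f)$. By~\eqref{eq:kostant} and the continuity of $\sigma$, we get $N_\lambda(\gamma)\leq d(1,\gamma)+C$. Moreover, some $f$ in the family satisfies $f\leq N_\lambda+C$. Since it controls $h$, we have $-h(\gamma)\leq f(\alpha\gamma)+C'\leq N_\lambda(\gamma)+C''$.
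\end{proof}

A family $\cF$ is \emph{thin} if, for some $m$ and $\delta'$, the kernel $(f,y)\mapsto f(y)$ on $\cF\times\Gamma$ has no directed $m$-frame of gap $\delta'$. For an orbit closure, this can be checked on the orbit. Given a family $\cF$ and $y\in\Gamma$, let
$$y^*(x)=\max_{f\in\cF}\big(f(y)-f(x)\big),\qquad s(y)=y^*(1)=\max_{f\in\cF}f(y).$$
The closure of $\{y^*-s(y)\mid y\in\Gamma\}$ is a family $\cF^*$, the \emph{dual} of $\cF$. By definition,
\begin{equation}\label{eq:dual}
\forall f\in\cF,\quad\pair{f}{y^*-s(y)}\geq f(y)-s(y).
\end{equation}

The dual of a thin family is thin. Indeed, let $(y_i^*,x_i,p_i,q_i)$ be a directed frame, and choose $f_i\in\cF$ with $f_i(y_i)-f_i(x_i)=y_i^*(x_i)$. Then $(f_i,y_i,q_i+f_i(x_i),p_i)$ is a directed frame for $\cF$, with the same gap.

\begin{lem}\label{lem:thin}
Every thin family contains a standard family.
\end{lem}

\begin{proof}
Choose $m\geq1$ minimal such that some subfamily $\cF$ has no directed $(m+1)$-frame of gap $\delta'$, for some $\delta'$. By minimality, the orbit of each $f\in\cF$ contains a directed $m$-frame $(\alpha_i\cdot f,y_i,p_i,q_i)$ of gap $\delta'$. It remains a frame when $f$ is perturbed. By compactness and Lemma~\ref{lem:basis}, there are a finite set $F\subset\Gamma$ and a constant $C$ such that $s(y)\leq\max_{\alpha\in F}(\alpha\cdot f)(y)+C$ for all $f\in\cF$ and $y\in\Gamma$. By~\eqref{eq:dual} and semicontinuity,
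\begin{equation}\label{eq:irreducible}
\forall f\in\cF,\ \forall f'\in\cF^*,\quad\max_{\alpha\in F}\pair{\alpha\cdot f}{f'}\geq-C.
\end{equation}
Choose ergodic extensions $B=G/P\times\cF$ and $B'=G/P\times\cF^*$. By~\eqref{eq:irreducible} and quasi-invariance, the pairing is finite on a non-null subset of $B\times B'$. So Proposition~\ref{pro:cocycle} applies. Its last inequality and~\eqref{eq:irreducible} show that $\min_{\alpha\in F}u(\alpha b)$ is bounded above. For each $\alpha$, the function $u(\alpha b)-u(b)=c(\alpha,b)-\lambda\sigma(\alpha,\xi(b))$ is bounded. Hence $u$ is bounded above, and we already know that it is bounded below.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:horo}}

Let $h$ be the limit of $d(\cdot,x_k)-d(1,x_k)$. After passing to a subsequence, the limits
$$Q(\alpha,\beta)=\lim_{k\to\infty}\big(d(\alpha x_k,\beta x_k)-2d(1,x_k)\big)\in[-\infty,\infty)$$
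exist. The kernel $Q$ is symmetric and left-invariant, and it has no $(n+1)$-frame of gap $\delta$. By the triangle inequality, the function $\varphi=h$ satisfies
\begin{equation}\label{eq:constraint}
\forall\alpha,\beta\in\Gamma,\quad Q(\alpha,\beta)\leq\pair{\alpha\varphi}{\beta\varphi}.
\end{equation}
By Lemmas~\ref{lem:enough} and~\ref{lem:thin}, it suffices to find a thin or standard family whose elements control $h$. There are two cases.

\medskip

\textbf{First case: $Q$ is identically $-\infty$.} Suppose that $(\alpha_ih,y_i,p_i,q_i)$ is a directed $(n+1)$-frame of gap $\delta$. Give the point $\alpha_ix_k$ the weight $p_i+d(1,x_k)-t$, and give its partner $y_i$ the weight $q_i+t$. For $t$ large, the conditions between two points $y_i$ hold. All the other conditions then hold for $k$ large, so $(\Gamma,d)$ has an $(n+1)$-frame of gap $\delta$. This is a contradiction.

So the orbit closure $\cH$ of $h$ is thin, and so is $\cH^*$. Take a directed frame of gap $\delta$ and of maximal size for $\cH$. We may take its functions in the orbit of $h$. Lemma~\ref{lem:basis} and~\eqref{eq:dual} then show that every element of $\cH^*$ controls $h$.

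\medskip

\textbf{Second case: $Q$ takes a finite value.} We first make $h$ extremal, by the iteration used in~\cite{dress,lang}. For a $1$-Lipschitz function $\varphi$ satisfying~\eqref{eq:constraint}, let
$$\varphi^\dagger(y)=\sup_\beta\big(Q(1,\beta)-\beta\varphi(y)\big).$$
This function is finite, $1$-Lipschitz and at most $\varphi$. Since $\alpha\varphi^\dagger+\beta\varphi\geq Q(\alpha,\beta)$, the function $(\varphi+\varphi^\dagger)/2$ again satisfies~\eqref{eq:constraint}. Starting from $h$, this iteration gives a decreasing sequence $h_j\geq h_j^\dagger\geq h^\dagger$. Its limit $\bar h\leq h$ satisfies~\eqref{eq:constraint}, and $\bar h^\dagger\geq h_j^\dagger=2h_{j+1}-h_j$ for all $j$. Hence $\bar h^\dagger=\bar h$, that is,
\begin{equation}\label{eq:extremal}
\forall\alpha,y\in\Gamma,\quad\alpha\bar h(y)=\sup_\beta\big(Q(\alpha,\beta)-\beta\bar h(y)\big).
\end{equation}
Let $\cF$ be the closure of $\{\alpha\bar h-\alpha\bar h(1)\mid\alpha\in\Gamma\}$.

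\medskip

\emph{Every element of $\cF$ controls $h$.} Let $Q_0(\alpha,\beta)=Q(\alpha,\beta)-\alpha\bar h(1)-\beta\bar h(1)$. By~\eqref{eq:extremal}, we have $\sup_\beta Q_0(\alpha,\beta)=0$ for every $\alpha$. Let $M=2(n+2)(\delta+2)$. We claim that there is a finite set $F$ such that $\max_{\beta\in F}Q_0(\alpha,\beta)\geq-M$ for all $\alpha$.

If not, choose inductively $\alpha_j,\beta_j$, for $1\leq j\leq n+1$, such that
$$Q_0(\alpha_j,\beta_j)>-1,\qquad Q_0(\alpha_j,\alpha_i)<-M\ \text{ and }\ Q_0(\alpha_j,\beta_i)<-M\ \text{ for } i<j.$$
Give $\beta_j$ the weight $t_j=j(\delta+2)$, and give its partner $\alpha_j$ the weight $-t_j-\delta-1$. The conditions for $(\beta_i,\beta_j)$ with $i\neq j$, and for $(\alpha_i,\beta_j)$ with $i<j$, hold because $Q_0\leq0$. The others hold by construction. So $Q_0$ has an $(n+1)$-frame of gap $\delta$, a contradiction.

By the claim and~\eqref{eq:constraint}, the function $f\mapsto\max_{\beta\in F}\pair{f}{\beta\bar h}$ is bounded below on a dense subset of $\cF$, hence on $\cF$. Since $\bar h\leq h$, the assertion follows.

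\medskip

\emph{The family $\cF$ is standard or contains a thin family.} Assume that $\cF$ is not standard, and choose an ergodic extension $B=G/P\times\cF$. There is a decreasing sequence of non-null sets $B_j\subset B$ such that the pairing is at most $-j$ almost everywhere on $B_j\times B$. Indeed, if the pairing is almost everywhere $-\infty$, take $B_j=B$. Otherwise apply Proposition~\ref{pro:cocycle} with $B'=B$. The function $u$ is not bounded above, and we take $B_j=\{u\geq j+C\}$. By compactness, some $f_\infty\in\cF$ lies in the support of the projection of the measure of every $B_j$. We will show that its orbit closure is thin.

Suppose that $(\alpha_if_\infty,y_i,p_i,q_i)$ is a directed $(n+1)$-frame of gap $\delta$. Fix $t$ such that $d(y_i,y_l)<q_i+q_l+2t$ for all $i,l$, and let $j$ be large. Choose independent random points of $B_j$ whose projections $f_i$ are so close to $f_\infty$ that $(\alpha_if_i,y_i,p_i,q_i)$ is still a frame. By quasi-invariance, we have almost surely
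$$\pair{\alpha_if_i}{\alpha_lf_l}\leq-j+d(\alpha_i,\alpha_l)<p_i+p_l-2t\qquad\text{for } i\neq l.$$
These strict inequalities, and those of the frame, persist when each $\alpha_if_i$ is replaced by a sufficiently close function $\gamma_i\bar h-c_i$, with $\gamma_i\in\Gamma$ and $c_i\in\R$. By~\eqref{eq:extremal}, choose $\beta_i$ such that
$$Q(\gamma_i,\beta_i)-\beta_i\bar h(y_i)>c_i+p_i+q_i+\delta.$$
Give $\gamma_i$ the weight $c_i+p_i-t$, and give its partner $\beta_i$ the weight $\beta_i\bar h(y_i)+q_i+t$. For $i\neq l$, inequality~\eqref{eq:constraint} gives
\begin{align*}
Q(\gamma_i,\gamma_l)&<c_i+c_l+p_i+p_l-2t,\\
Q(\gamma_i,\beta_l)&\leq\gamma_i\bar h(y_l)+\beta_l\bar h(y_l)<c_i+p_i+q_l+\beta_l\bar h(y_l),\\
Q(\beta_i,\beta_l)&\leq\beta_i\bar h(y_i)+\beta_l\bar h(y_l)+d(y_i,y_l)<\beta_i\bar h(y_i)+\beta_l\bar h(y_l)+q_i+q_l+2t.
\end{align*}
So $Q$ has an $(n+1)$-frame of gap $\delta$. This contradiction concludes the proof of Proposition~\ref{pro:horo}. \qed

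\section{Actions of finite rank are superrigid}\label{sec:superrigid}

We now prove Theorem~\ref{thm:A}. Let $\tau(\gamma)=\lim d(1,\gamma^k)/k$, and define
$$\Lambda=\{\lambda\in\fa^*\mid N_\lambda-d(1,\cdot)\text{ is bounded above on }\Gamma\},\qquad N=\sup_{\lambda\in\Lambda}N_\lambda.$$
The set $\Lambda$ contains $0$ and is invariant under $W$ and $-1$. We have $N(\ell(\gamma))\leq\tau(\gamma)$ for every $\gamma$. By Lemma~\ref{lem:closing}, the vectors $\ell(\gamma)$ span $\fa$, so $N$ is finite. It is a $W$-invariant seminorm. The uniqueness in Theorem~\ref{thm:A} also follows from Lemma~\ref{lem:closing}.

\subsection{Translation lengths}

The following way of producing horofunctions goes back to Karlsson~\cite{karlsson}.

\begin{lem}\label{lem:karlsson}
Let $S\subset\Gamma$ be finite and let $w:S\to\R$. Assume that the excess $d(1,s_1\cdots s_k)-\sum_iw(s_i)$ is not bounded above on words in $S$. Then there are a horofunction $h$ and a sequence $(s_i)$ in $S$ such that $-h(s_1\cdots s_k)\geq\sum_{i\leq k}w(s_i)$ for all $k$.
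\end{lem}

\begin{proof}
There are arbitrarily long words $x=s_1\cdots s_m$ whose excess is at least that of every shorter word. Comparing $x$ with its suffixes gives $d(1,x)-d(s_1\cdots s_k,x)\geq\sum_{i\leq k}w(s_i)$ for $k\leq m$. We conclude by passing to a limit.
\end{proof}

Apply the lemma with $S=\{\gamma\}$ and $w=\tau(\gamma)-\eps$, and let $\eps\to0$. By compactness, we get a horofunction with $-h(\gamma^k)\geq k\tau(\gamma)$ for all $k\geq0$. By Proposition~\ref{pro:horo}, there is $\lambda\in\Lambda$ such that $\tau(\gamma)\leq N_\lambda(\ell(\gamma))$. Hence
\begin{equation}\label{eq:translation}
\forall\gamma\in\Gamma,\ \exists\lambda\in\Lambda,\quad\tau(\gamma)=N(\ell(\gamma))=N_\lambda(\ell(\gamma)).
\end{equation}
This proves the first assertion of Theorem~\ref{thm:A}.

Now apply the lemma with $w=N+\eps$. Its conclusion would give $-h(s_1\cdots s_k)\geq N(s_1\cdots s_k)+\eps k$, contradicting Proposition~\ref{pro:horo}. So, for every finite $S\subset\Gamma$ and every $\eps>0$, there is a constant $C_{S,\eps}$ such that
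\begin{equation}\label{eq:words}
\forall s_1,\dots,s_k\in S,\quad d(1,s_1\cdots s_k)\leq\sum_{i=1}^kN(s_i)+\eps k+C_{S,\eps}.
\end{equation}

\subsection{The seminorm is polyhedral}

\begin{pro}\label{pro:finite}
Let $x_1,\dots,x_m\in X$, let $S\subset\Gamma$ be finite, and let $\eps>0$. There are $z_1,\dots,z_m\in E$ such that, for all $i,j$ and all $s\in S\cup\{1\}$,
$$d(z_i,sz_j)\leq N(x_i,sx_j)+\eps\qquad\text{and}\qquad d(z_i,z_j)\geq N(x_i,x_j)-2\eps.$$
\end{pro}

\begin{proof}
We first show that, for any $x,y\in X$, there is $\gamma\in\Gamma$ such that
\begin{equation}\label{eq:axis}
N(x,y)+N(y,\gamma x)\leq\tau(\gamma)+\eps.
\end{equation}
Since $\eps$ is arbitrary, we may move $y$ slightly. So assume that $g^{-1}x$ and $g^{-1}y$ lie in the standard flat and differ by a positive multiple of $\nu(a)$, with $g$ and $a$ as in Lemma~\ref{lem:closing}. For the element $\gamma$ given by that lemma, the left side of~\eqref{eq:axis} is arbitrarily close to $kN(\nu(a))$. By~\eqref{eq:translation}, so is $\tau(\gamma)$.

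Choose such an element $\gamma_{ij}$ for each pair $(x_i,x_j)$. We may assume that $S$ is symmetric and contains $1$ and all the $\gamma_{ij}$. In $V=\Gamma\times\{1,\dots,m\}$, join $(\gamma,i)$ to $(\gamma s,j)$, for $s\in S$, by an edge of length $N(x_i,sx_j)+\eps$. Let $\rho$ be the path pseudometric, and let $C_0=2\max_iN(x_0,x_i)$.

Consider a path from $(\gamma,i)$ to $(\gamma',j)$ with $k$ edges and length $T$, and cut it into at most $k/L+1$ blocks of at most $L$ edges. By~\eqref{eq:words}, applied to $S^L$,
$$d(\gamma,\gamma')\leq T-\eps k+(C_0+1)(k/L+1)+C_{S^L,1}.$$
Fix $L\geq(C_0+1)/\eps$. Then the map $(\gamma,i)\mapsto\gamma o$ satisfies the assumption of Lemma~\ref{lem:lipschitz}. Let $z_i$ be the image of $(1,i)$ under the resulting $1$-Lipschitz map. This gives the upper bounds. Finally,
$$\tau(\gamma_{ij})\leq d(z_i,z_j)+d(z_j,\gamma_{ij}z_i)\leq d(z_i,z_j)+N(x_j,\gamma_{ij}x_i)+\eps,$$
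and the lower bounds follow from~\eqref{eq:axis}.
\end{proof}

In particular, $(\fa,N)$ has no $(n+1)$-frame of gap $\delta$. We now argue as in~\cite[Proposition~2.6]{jorgensen_lang}. Suppose that $N$ is differentiable at points $v_1,\dots,v_{n+1}$ with $N(v_i)=1$, and that the differentials are distinct up to sign. Then $N(v_i\pm v_j)<2-\eps$ for all $i\neq j$ and some $\eps>0$. For $T$ large, the points $\pm Tv_i$ with weights $T(1-\eps/2)$ form a frame of gap $\delta$, which is impossible. So the differential of $N$ takes at most $n$ non-zero values up to sign. By density of the points of differentiability, this proves assertion~1.

Let $\lambda_i$ be one of these values. It equals $N$ on a non-empty open cone. By Lemma~\ref{lem:closing}, this cone contains a $W$-translate of some $\ell(\gamma)$. At that point, $\lambda_i$ is the only supporting form of $N$. By~\eqref{eq:translation}, we deduce that $\lambda_i\in\Lambda$. So $N$ is the maximum of finitely many $N_\lambda$ with $\lambda\in\Lambda$, which proves assertion~2.

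\subsection{The logarithmic error}

A \emph{length} on $\Gamma$ is a non-negative, symmetric, subadditive function.

\begin{lem}\label{lem:log}
Let $N$ and $|\cdot|$ be lengths on $\Gamma$, the second one being proper. Assume that, for some $C_1$, for every $\gamma$ and every $t\in[0,|\gamma|]$ we can write $\gamma=x^{-1}y$ with
$$|x|\leq t+C_1,\qquad|y|\leq|\gamma|-t+C_1,\qquad N(x)+N(y)\leq N(\gamma)+C_1.$$
If $d(1,\gamma)\leq N(\gamma)+o(|\gamma|)$, then $d(1,\gamma)\leq N(\gamma)+C\log(2+|\gamma|)$ for some $C$.
\end{lem}

\begin{proof}
Let $\varphi(t)=D\log(1+t)+\eps t$, where $0<\eps\leq1$ and $D\geq1$. The function $d(1,\cdot)-N-\varphi(|\cdot|)$ attains its maximum $M$ at some $\gamma$. Let $T=|\gamma|$. We will show that $T<(n+2)D$ if $D$ is large in terms of $n$, $\delta$ and $C_1$. Then $M$ is bounded above independently of $\eps$, and the lemma follows by letting $\eps\to0$.

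Suppose that $T\geq(n+2)D$. For $i=\pm1,\dots,\pm(n+1)$, let $\theta_i=i/(2n+4)$. For each $i>0$, write $\gamma=z_i^{-1}z_{-i}$ with $|z_{\pm i}|\leq T(\frac12+\theta_{\pm i})+C_1$ and $N(z_i)+N(z_{-i})\leq N(\gamma)+C_1$.

If $j\neq-i$, the number $\theta=\theta_i+\theta_j$ satisfies $\frac1{2n+4}\leq|\theta|\leq1-\frac1{n+2}$. We have $\varphi'\leq2$ beyond $T/(n+2)$. By strict concavity of the logarithm, there is $c>0$, depending only on $n$, such that
$$\varphi(|z_i|+|z_j|)\leq\varphi(T(1+\theta))+4C_1\leq\varphi(T)+\theta T\varphi'(T)-cD+4C_1.$$
Give $z_i$ the weight
$$p_i=N(z_i)+\tfrac12\big(M+\varphi(T)\big)+\theta_iT\varphi'(T)-\tfrac14cD.$$
By definition of $M$, we have, for $j\neq-i$,
$$d(z_i,z_j)\leq N(z_i)+N(z_j)+M+\varphi(|z_i|+|z_j|)\leq p_i+p_j-\tfrac12cD+4C_1.$$
On the other hand,
$$d(z_i,z_{-i})=N(\gamma)+M+\varphi(T)\geq p_i+p_{-i}+\tfrac12cD-C_1.$$
For $D$ large, this is an $(n+1)$-frame of gap $\delta$, a contradiction.
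\end{proof}

Assume that $\Gamma$ is uniform, and take $|\gamma|=|\kappa(\gamma)|$. The pseudometric $N$ is additive along the CAT(0) geodesics of $X$, and every point of $X$ is uniformly close to $\Gamma x_0$. This gives the decompositions required in Lemma~\ref{lem:log}. It also shows that, for any $L\geq1$, we can write $\gamma=s_1\cdots s_k$ with
$$k\leq|\gamma|/L+1,\qquad|s_i|\leq L+C_2,\qquad\sum_iN(s_i)\leq N(\gamma)+C_2k,$$
where $C_2$ does not depend on $L$. By~\eqref{eq:words}, we get $d(1,\gamma)\leq N(\gamma)+o(|\gamma|)$. So Lemma~\ref{lem:log} proves assertion~3, and the proof of Theorem~\ref{thm:A} is complete. \qed

\section{Cobounded actions are proper}\label{sec:simple}

In this section, $G$ is almost simple. Then $W$ acts irreducibly on $\fa$, so $N$ is either zero or a norm. Moreover, $\Gamma$ has property (T), so it is finitely generated.

\begin{cor}\label{cor:dichotomy}
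If $N=0$, then $d(o,\gamma o)\leq C\log(2+|\gamma|_S)$, where $|\cdot|_S$ is a word length. If $N\neq0$, then the action is proper and $n\geq n(W)$. This bound is attained if $G$ is split over $\R$, or if $G=\SL(m,\K)$ with $m\neq4$.
\end{cor}

\begin{proof}
If $N=0$, then $d(1,\gamma)=o(|\gamma|_S)$ by~\eqref{eq:words}, and Lemma~\ref{lem:log} applies to the word length. If $N$ is a norm, the action is proper by assertion~2 of Theorem~\ref{thm:A}. The forms defining the facets of its unit ball are permuted by $W$ and $-1$, so $n\geq n(W)$ by assertion~1.

By~\cite{haettel}, the groups $\GL(m,\K)$, $\SO(p,q)$ with $p\leq q$, and $\Sp(2p,\R)$ act properly and cocompactly on injective spaces. These spaces are quasi-isometric to the associated symmetric spaces or extended buildings, so their ranks are $m$, $p$ and $p$ (see~\cite{jorgensen_lang,wenger}). This settles $\SL(m,\K)$ for $m\neq4$ and the split real groups of types $B$, $C$ and $D$, including $\SL(4,\R)$. The split real groups of types $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$ map with finite kernel to $\SO(3,4)$, $\SO(12,14)$, $\GL(27,\R)$, $\Sp(56,\R)$ and $\SO(120,128)$ respectively.
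\end{proof}

\begin{thm}\label{thm:cobounded}
Assume that $E$ is unbounded and that $\Gamma$ acts coboundedly. Then the action is proper, $\Gamma$ is uniform, $W$ has type $B_r$ or $D_r$, and $(\fa,N)$ is isometric to $\ell^\infty_r$.
\end{thm}

\begin{proof}
Let $D$ be such that every point of $E$ lies within distance $D$ of $\Gamma o$.

\medskip

We first show that $N\neq0$. Otherwise, Proposition~\ref{pro:finite} gives points $z_k\in E$ such that $d(z_k,\gamma z_k)\to0$ for every $\gamma$. Let $r_k=d(z_k,o)$. Then $d(z_k,\gamma o)-r_k\to0$ for every $\gamma$, so
\begin{equation}\label{eq:flat}
\forall z\in E,\quad\limsup_{k\to\infty}|d(z_k,z)-r_k|\leq D.
\end{equation}
If $(r_k)$ had a bounded subsequence, $E$ would be bounded. So $r_k\to\infty$. By~\eqref{eq:flat}, after passing to a subsequence we may assume that $r_j\geq3D+3$ and $d(z_j,z_k)\leq r_k+D+1$ for all $j<k$. The balls $B(z_k,r_k-D-1)$ then intersect pairwise. By injectivity they have a common point, which contradicts~\eqref{eq:flat}. So $N$ is a norm, and the action is proper.

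\medskip

Next, we show that $\Gamma$ is uniform. Since the action is proper and cobounded, for every $R$ the number of elements $\gamma$ with $d(z,\gamma z)\leq R$ is bounded independently of $z\in E$. By Proposition~\ref{pro:finite}, the number of elements $\gamma$ with $N(x,\gamma x)\leq R-1$ is bounded independently of $x\in X$. Let $O$ be a compact neighbourhood of $1$ in $G$. The projections $gO\to\Gamma\bs G$, for $g\in G$, then have uniformly bounded multiplicity, so the volumes of their images are bounded away from zero. A maximal family of disjoint images is therefore finite, and $\Gamma\bs G$ is compact.

\medskip

It follows that $E$ is quasi-isometric to $X$. So its asymptotic rank is $r$ (see~\cite{wenger}), and we may take $n=r$ by~\cite[Theorem~1.2]{jorgensen_lang}. The norm $N$ is then the maximum of the absolute values of $r$ linear forms, so $(\fa,N)$ is isometric to $\ell^\infty_r$. Finally $n(W)\leq r$, and by the table in the introduction, $W$ has type $B_r$ or $D_r$.
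\end{proof}

\end{document}
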